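# The asymptotic solution of the $A_k$-realization problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k(d)$ be the largest $k$ such that a complex plane curve of degree $d$ has a singular point of type $A_k$. It was known that $\frac7{12}d^2+O(d)\le k(d)\le\frac34d^2+O(d)$. We prove that $k(d)=\frac34d^2+O(d)$, by giving an explicit polynomial of degree at most $2n+2$ with an $A_{3n^2-1}$ point. We also show that every $A_k$ is the only singularity of an irreducible plane curve of degree $\sqrt{4k/3}+O(k^{1/3})$. As an application, we determine asymptotically which two-strand torus knots admit an optimal or algebraic cobordism to $T(p,q)$. This answers questions of Feller and of Baader and Feller.

## 1. Introduction

### 1.1 The problem and previous results

A point of a complex plane curve has type $A_k$ if the curve is given by $y^2=x^{k+1}$ in suitable local analytic coordinates. These are exactly the isolated singular points of multiplicity two. The *$A_k$-realization problem* asks which of them occur in a given degree.

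Let $k(d)$ be the largest $k$ that occurs in degree $d$, or equivalently in degree at most $d$. Let $d(k)$ be the least degree in which $A_k$ occurs. Gusein-Zade and Nekhoroshev [GN] proved that
$$k(d)\le (d-1)^2-\lfloor d/2\rfloor\big(\lfloor d/2\rfloor-1\big)<\tfrac34d^2. \tag{1}$$
The known asymptotic lower bounds for $k(d)/d^2$ were the following; see [Sch] for the history.

| Constant | Source |
|---|---|
| $1/2$ | the curves $(y-x^n)^2=y^{2n}$ |
| $15/28\approx0.5357$ | Gusein-Zade and Nekhoroshev [GN] |
| $4-2\sqrt3\approx0.5359$ | Cassou-Noguès and Luengo |
| $7/12\approx0.5833$ | Orevkov [O], using an example of Luengo |

Kollár [K] lists $7/12$ as the record in 2026.

The problem has a topological version, which motivated Feller's work on cobordisms between torus knots [F]. Call a smooth oriented cobordism from the torus link $T(2,\ell)$ to $T(p,q)$ *optimal* if it is connected and has Euler characteristic $(\ell-1)-(p-1)(q-1)$. Call a cobordism *algebraic* if it is the part of a smooth algebraic curve in $\mathbb C^2$ lying between two concentric round spheres, both transverse to the curve.

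Orevkov [O] and Feller [F] constructed optimal cobordisms from $T(2,\ell)$ to $T(d,d)$ for $\ell\le\frac23d^2+O(d)$. Feller showed that his are algebraic and left open whether $\frac23$ is best possible.

Let $d_{\rm sm}(k)$ be the least $d$ for which there is an optimal cobordism from $T(2,k+1)$ to $T(d,d)$. Baader and Feller [BF] determined the cobordism distance between $T(2,\ell)$ and $T(d,d)$ up to an error $O(d)$. Their cobordisms are not optimal, and the asymptotic ratio $k/d_{\rm sm}(k)^2$ remained undetermined between $\frac23$ and $\frac34$. They asked whether its lower limit is less than $\frac34$, and suspected that it is not [BF, Appendix A].

### 1.2 Results

We show that the constant is $\frac34$ in all of these problems.

Define polynomials $s_j\in\mathbb Z[u,v]$ by
$$s_0=3,\qquad s_1=1+v,\qquad s_2=1+v^2,\qquad s_{j+3}=(1+v)s_{j+2}-vs_{j+1}+us_j,$$
and put
$$G_n(u,v)=2\,(s_{2n+2}-2s_{2n+1}+s_{2n})-(s_{n+1}-s_n)^2. \tag{2}$$

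**Theorem 1.** *For $n\ge3$, the polynomial $G_n(y-x^3,\,y)$ has degree at most $2n+2$ and has a singular point of type $A_{3n^2-1}$ at the origin. Hence $k(d)\ge3(\lfloor d/2\rfloor-1)^2-1$ for $d\ge8$, and*
$$k(d)=\tfrac34d^2+O(d).$$

For example, Theorem 1 and (1) give $7202\le k(100)\le7351$.

Gusein-Zade and Nekhoroshev also consider the largest $k'(d)$ such that $A_{k'(d)}$ is adjacent to some isolated homogeneous singularity of degree $d$. They note that $k'(d)\ge k(d)$ and that $k'(d)$ also satisfies (1) [GN, final remark]. So Theorem 1 gives $k'(d)=\frac34d^2+O(d)$ as well.

Our curves satisfy about $\frac34d^2$ conditions in a space of dimension about $\frac12d^2$. One therefore cannot count on reaching all smaller $k$ by deforming them. A variant of the construction does reach every $k$, and it also removes all other singular points. Let $d_{\rm irr}(k)$ be the least degree of an irreducible curve in $\mathbb P^2$ that has exactly one singular point, of type $A_k$.

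**Theorem 2.** *Both $d(k)$ and $d_{\rm irr}(k)$ equal $\sqrt{4k/3}+O(k^{1/3})$.*

Following Schneider [Sch], say that a polynomial has *bidegree $(p,q)$* if all its monomials $x^iy^j$ satisfy $i/q+j/p\le1$. Let $k(p,q)$ be the largest $k$ such that a curve of this bidegree has an $A_k$ point.

**Theorem 3.** *Let $3\le p\le q$.*

*(a) We have $\ \frac34pq-4q\sqrt p\ \le\ k(p,q)\ \le\ \frac34pq+2$.*

*(b) For every $1\le \ell\le k(p,q)+1$ there is an algebraic cobordism from $T(2,\ell)$ to $T(p,q)$. For odd $\ell$ it is optimal.*

*(c) If there is an optimal cobordism from $T(2,\ell)$ to $T(p,q)$, then $\ell\le\frac34pq+2$.*

The upper bounds come from the classical signature obstruction. The new content is that they are asymptotically attained as $p\to\infty$, uniformly in $q\ge p$.

**Corollary 4.** *For $d\ge8$ and $1\le\ell\le3(\lfloor d/2\rfloor-1)^2$, there are algebraic cobordisms from $T(2,\ell)$ to $T(d,d)$ and to $T(d,d+1)$. Moreover,*
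$$d_{\rm sm}(k)=\sqrt{4k/3}+O(1).$$

Thus the factor $\frac23$ is not best possible for optimal or algebraic cobordisms, and the question of Baader and Feller has a negative answer.

### 1.3 The idea

We use the symmetric quadratic form
$$Q(a,b,c)=a^2+b^2+c^2-2ab-2bc-2ca=(c-a-b)^2-4ab. \tag{3}$$
The curves $Q(x^n,y^n,z^n)=0$ of Persson [P] and Hirano [H], which are also used in [BF], have degree $2n$ and $3n$ points of type $A_{n-1}$. Their total Milnor number has the right size, but it is spread over many points on three lines.

We make two changes. First, we replace $x,y,z$ by the three roots of a cubic. Since $Q$ is symmetric, the result is still a polynomial, and the three lines are replaced by the single curve on which the constant term of the cubic vanishes. Second, we apply $T^n(T-1)$ to the roots instead of $T^n$. This concentrates the singularities along that curve at one point.

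We also use the substitution $(u,v)=(y-x^b,y^a)$, a device from [GN] and [O].

## 2. Preliminaries

Write $\mathcal O$ for the ring of germs of holomorphic functions at a point of $\mathbb C^2$, and $\mathfrak m$ for its maximal ideal.

**Lemma 5.** *Let $x,y$ be local coordinates, let $P,W\in\mathcal O$, and let $h\ge3$. Suppose that*
$$\partial_xP(0,0)\ne0,\qquad \operatorname{ord}_yP(0,y)=m,\qquad \operatorname{ord}_yW(0,y)=\rho,$$
*where $0\le\rho<m<\infty$. Then $P^2-x^hW$ has type $A_{hm+\rho-1}$.*

*Proof.* Put $K=hm+\rho$. The functions $P,y$ are local coordinates. Give them weights $K/2$ and $1$, and note that $K/2>m$.

We have $P=xE+P(0,y)$ with $E$ a unit. Hence
$$x=E^{-1}\big(P-P(0,y)\big)=c_1y^m+\text{terms of higher weight},\qquad c_1\neq0.$$
Since $W-W(0,y)$ is divisible by $x$ and $\rho<m$, the lowest-weight part of $W$ is $c_2y^\rho$ with $c_2\ne0$. Therefore
$$P^2-x^hW=P^2-c_1^hc_2\,y^K+\text{terms of weight}>K.$$
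This germ is semi-quasihomogeneous, so its Milnor number is that of its principal part, namely $K-1$ [AGV, §12]. It has multiplicity two, so it has type $A_{K-1}$. ∎

Let $R$ be a polynomial ring over $\mathbb C$. Let $C\in R[T]$ be a monic cubic with roots $T_1,T_2,T_3$, and let $f\in R[T]$. We write $f_\alpha=f(T_\alpha)$ and define
$$\Phi(C,f)=Q(f_1,f_2,f_3).$$
This expression is symmetric in the roots, so it belongs to $R$.

We will use the following observation several times. Suppose that at some point the cubic $C$ has one simple root and one double root. By the implicit function theorem, the simple root extends to an element of $\mathcal O$. So $C$ is the product of a linear and a quadratic factor over $\mathcal O$. Every polynomial expression over $\mathcal O$ that is symmetric in the two roots of the quadratic factor then belongs to $\mathcal O$.

## 3. Proof of Theorem 1

Take $R=\mathbb C[u,v]$ and
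$$C=T(T-v)(T-1)-u,\qquad f=T^n(T-1).$$
The polynomials $s_j$ of §1.2 are the power sums of the roots of $C$. Since $Q(a,b,c)=2(a^2+b^2+c^2)-(a+b+c)^2$, formula (2) says that $G_n=\Phi(C,f)$.

**Proposition 6.** *Let $n\ge3$.*

*(a) Every monomial $u^iv^j$ of $G_n$ satisfies $3i+j\le2n+2$.*

*(b) There are units $E,W\in\mathbb C\{u,v\}$ such that*
$$G_n=\big(uE+v^n(1-v)\big)^2-u^nW.$$

*(c) For all $a,b\ge1$, the polynomial $G_n(y-x^b,\,y^a)$ has a point of type $A_{abn^2-1}$ at the origin.*

*Proof.* (a) Consider the polynomial
$$\Phi\big(T(T-v)(T-z)-u,\ T^n(T-z)\big)\in\mathbb C[u,v,z].$$
Replacing $(u,v,z)$ by $(\lambda^3u,\lambda v,\lambda z)$ multiplies the roots of the cubic by $\lambda$. It therefore multiplies this polynomial by $\lambda^{2n+2}$. Setting $z=1$ gives (a).

(b) At $u=v=0$ the cubic is $T^2(T-1)$. Let $T_3\in\mathbb C\{u,v\}$ be the root with value $1$ at the origin. From $C(T_3)=0$ we get
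$$T_3-1=\frac{u}{T_3(T_3-v)},\qquad\text{and so}\qquad f_3\equiv u\pmod{\mathfrak m^2}.$$
The elementary symmetric functions of the other two roots are
$$e_1=T_1+T_2=1+v-T_3,\qquad e_2=T_1T_2=u/T_3.$$
Both lie in $\mathfrak m$. The power sum $T_1^l+T_2^l$ is a linear combination of monomials $e_1^ie_2^j$ with $i+2j=l$, so it lies in $\mathfrak m^2$ when $l\ge3$. In particular $f_1+f_2\in\mathfrak m^2$.

Put $P=f_3-f_1-f_2$. By (3),
$$G_n=P^2-4f_1f_2 .$$
We have just seen that $P\equiv u\pmod{\mathfrak m^2}$. On $u=0$ we have $\{T_1,T_2\}=\{0,v\}$ and $T_3=1$, so $P(0,v)=v^n(1-v)$. Thus $P=uE+v^n(1-v)$ with $E$ a unit. Finally,
$$4f_1f_2=4e_2^{\,n}(1-e_1+e_2)=u^n\cdot4T_3^{-n}(1-e_1+e_2),$$
and the last factor is a unit.

(c) Put $U=y-x^b$ and $V=y^a$, and use the local coordinates $(U,x)$. By (b),
$$G_n(U,V)=\widetilde P^{\,2}-U^n\widetilde W,\qquad \widetilde P=U\widetilde E+V^n(1-V),$$
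where $\widetilde E$ and $\widetilde W$ are units. Since $V^n\in\mathfrak m^2$, we have $\partial_U\widetilde P(0,0)\ne0$. On $U=0$ we have $V=x^{ab}$, so $\widetilde P$ vanishes to order $abn$ there. Apply Lemma 5 with $h=n$, $m=abn$ and $\rho=0$. ∎

*Proof of Theorem 1.* Take $a=1$ and $b=3$. Part (a) gives the degree bound, and part (c) gives the type of the singular point. Taking $n=\lfloor d/2\rfloor-1$ gives the lower bound for $k(d)$. Together with (1), this gives $k(d)=\frac34d^2+O(d)$. ∎

**Example.** The case $n=3$ can be checked by hand. Put $A=1-4v+8v^2$ and $B=v^3(1-3v+4v^2)$. Then
$$G_3=Au^2+2Bu+v^6(1-v)^2,\qquad A\,G_3=(Au+B)^2+4v^9(1-2v).$$
So $G_3$ has type $A_8$, and the octic $G_3(y-x^3,y)$ has type $A_{26}$.

## 4. Proof of Theorem 2

We first construct a family of curves with adjustable exponents. We then show that these exponents produce every large Milnor number.

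### 4.1 Curves with exactly one singular point

Call a quadruple of integers $(m,j,i,r)$ *admissible* if
$$i\in\{2,3,4\},\qquad j\ge6,\qquad 0\le r\le j+1-i,\qquad m>2j.$$
For such a quadruple, put
$$K=m(3m-3j+i)+j+r. \tag{4}$$

**Proposition 7.** *For every admissible quadruple there is a reduced curve of degree $2m+2$ in $\mathbb P^2$ with exactly one singular point, of type $A_{K-1}$. If $K>2(m+1)^2$, this curve is irreducible.*

*Proof.* Take $R=\mathbb C[x,y,z]$. Let $\mathcal H$ be the space of forms of degree $j-i$ in $x,y,z,T$. For $H\in\mathcal H$ put
$$\begin{aligned}
C&=T\big((T-y)(T-z)-xz\big)-x^3,\\
g&=T^j(T-z)+x^i\big(y^rz^{\,j+1-i-r}+xH\big),\\
f&=T^{m-j}g .
\end{aligned}$$
The polynomials $C$ and $f$ are homogeneous of degrees $3$ and $m+1$. Hence $F_H=\Phi(C,f)$ is a form of degree $2m+2$.

On the line $x=0$, the roots of $C$ are $0,y,z$, and $f=T^m(T-z)$. So
$$F_H(0,y,z)=y^{2m}(y-z)^2 .$$
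The curve $F_H=0$ therefore meets this line only at $(0:0:1)$ and $(0:1:1)$. We treat these two points and then the complement of the line.

**Step 1: the point $(0:0:1)$ has type $A_{K-1}$.**

Set $z=1$. At the origin, $C=T^2(T-1)$. Let $T_3\in\mathcal O$ be the root near $1$. Then $T_3(0,y)=1$, and implicit differentiation gives $\partial_xT_3(0,0)=1$. Since $i\ge2$, it follows that $f_3\equiv x\pmod{\mathfrak m^2}$.

As before, $e_1=T_1+T_2$ and $e_2=T_1T_2=x^3/T_3$ lie in $\mathfrak m$. The sum $f_1+f_2$ is an $\mathcal O$-linear combination of power sums $T_1^l+T_2^l$ with $l\ge m-j\ge3$, so it lies in $\mathfrak m^2$. Thus $P=f_3-f_1-f_2$ satisfies
$$\partial_xP(0,0)=1,\qquad P(0,y)=y^m(1-y).$$

Write $g=g_0+x^ig_1$, where $g_0=T^j(T-1)$ and $g_1=y^r+xH$. Then
$$g(T_1)g(T_2)=g_0(T_1)g_0(T_2)+x^i\big[g_0(T_1)g_1(T_2)+g_0(T_2)g_1(T_1)\big]+x^{2i}g_1(T_1)g_1(T_2).$$
The first term equals $e_2^{\,j}(1-e_1+e_2)$, so it is divisible by $x^{3j}$. Hence the first and last terms are both divisible by $x^{i+1}$. On $x=0$ we have $\{T_1,T_2\}=\{0,y\}$, so the bracket restricts to $y^{j+r}(y-1)$. Therefore
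$$4f_1f_2=4e_2^{\,m-j}g(T_1)g(T_2)=x^{3(m-j)+i}\,W,\qquad W(0,y)=4y^{j+r}(y-1).$$
Since $j+r<2j<m$, Lemma 5 applies to $F_H=P^2-4f_1f_2$ and gives type $A_{K-1}$.

**Step 2: the point $(0:1:1)$ is smooth.**

Again set $z=1$. At this point $C=T(T-1)^2$. Now let $T_1\in\mathcal O$ denote the root near $0$. Then $T_1=x^3/(T_2T_3)$, so $T_1$ and $f_1$ are divisible by $x^3$. Modulo $x^3$ we therefore have
$$T_2+T_3\equiv1+y,\qquad T_2T_3\equiv y-x,\qquad (T_2-T_3)^2\equiv(y-1)^2+4x.$$

The divided difference $D=(f_2-f_3)/(T_2-T_3)$ is a symmetric polynomial in $T_2,T_3$, so it lies in $\mathcal O$. Its value at the point is the derivative of $T^m(T-1)$ at $T=1$, which is $1$. Hence
$$F_H=(f_2-f_3)^2+f_1(f_1-2f_2-2f_3)\equiv D^2\big((y-1)^2+4x\big)\pmod{x^3}.$$
So $\partial_xF_H=4$ at this point.

**Step 3: for almost every $H$, the curve is smooth on $x\ne0$.**

Set $x=1$, so that
$$C=T^3-(y+z)T^2+z(y-1)T-1 .$$
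For $a=(y,z)\in\mathbb C^2$, let $\nu(a)$ be the number of distinct roots of $C$.

We claim that the set $\{a:\nu(a)=\nu\}$ has dimension at most $\nu-1$. For $\nu=3$ this is clear. For $\nu=2$ it holds because the discriminant of the homogeneous cubic is a nonzero form: on $x=0$ it equals $y^2z^2(y-z)^2$. For $\nu=1$, a triple root $\omega$ satisfies
$$\omega^3=1,\qquad y+z=3\omega,\qquad z(y-1)=3\omega^2,$$
and these equations have finitely many solutions.

Let $\operatorname{ev}_a:\mathcal H\to\mathbb C^{\nu(a)}$ be the affine map that sends $H$ to the values of $f$ at the distinct roots. This map is surjective. Indeed, the roots are nonzero, and $H(1,y,z,T)$ ranges over all polynomials in $T$ of degree at most $j-i$, where $j-i\ge2$.

The number $F_H(a)$ is obtained by applying a quadratic form to $\operatorname{ev}_a(H)$. For $\nu(a)=3,2,1$ this form is, respectively,
$$Q(\alpha,\beta,\gamma),\qquad Q(\alpha,\alpha,\beta)=\beta^2-4\alpha\beta,\qquad Q(\alpha,\alpha,\alpha)=-3\alpha^2 .$$
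All three are nondegenerate. So the derivative of $F_H(a)$ with respect to $H$ vanishes exactly on
$$\Sigma=\{(a,H):\operatorname{ev}_a(H)=0\}.$$

The fibre of $\Sigma$ over $a$ has codimension $\nu(a)$ in $\mathcal H$. By the claim, $\dim\Sigma\le\dim\mathcal H-1$. Let $\mathcal H^\circ$ be the complement of the Zariski closure of the image of $\Sigma$ in $\mathcal H$. It is a dense open set, and $(a,H)\mapsto F_H(a)$ is a submersion on $\mathbb C^2\times\mathcal H^\circ$. By the parametric transversality theorem, $0$ is a regular value of $a\mapsto F_H(a)$ for almost every $H$.

**Step 4: irreducibility.**

For such an $H$ the curve has exactly one singular point, so it is reduced. Suppose it is the union of two curves of positive degrees $d_1$ and $d_2$. They meet only at the singular point, where they form the two branches of $A_{K-1}$ and have intersection number $K/2$. By Bézout's theorem, $K=2d_1d_2\le2(m+1)^2$. ∎

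### 4.2 Every large integer occurs

**Lemma 8.** *Every sufficiently large integer $K$ has the form (4) for an admissible quadruple with $m=\sqrt{K/3}+O(K^{1/3})$.*

*Proof.* For real $S>\sqrt{12K}$ put
$$\Delta(S)=\sqrt{S^2-12K},\qquad \xi(S)=\frac{S+\Delta(S)}6 .$$
Then $\xi(S)\big(S-3\xi(S)\big)=K$ and $\xi''=-2K/\Delta^3$.

Let $I$ be the interval on which $10K^{1/3}\le\Delta\le20K^{1/3}$. Its length has order $K^{1/6}$, so it contains more than $5000$ integers when $K$ is large. On $I$ we have
$$\tfrac1{4000}\le-\xi''\le\tfrac1{500}.$$

We first find an integer $S\in I$ for which the fractional part of $\xi(S)$ lies in $[0.4,0.6]$. As $S$ runs through consecutive integers of $I$, the differences $\xi(S+1)-\xi(S)$ decrease at each step by an amount between $\frac1{4000}$ and $\frac1{500}$. So one of the first $4001$ differences has fractional part in $[0.19,0.2]$. That difference and the next five all have fractional parts in $[0.18,0.2]$. During these six steps, $\xi(S)$ goes all the way around $\mathbb R/\mathbb Z$ in steps of length at most $0.2$. It must therefore visit $[0.4,0.6]$.

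Fix such an $S$, and write $\xi=\xi(S)$ and $\Delta=\Delta(S)$. Put $m=\lceil\xi\rceil=\xi+\theta$, so that $0.4\le\theta\le0.6$. Define the integers
$$s=6m-S=\Delta+6\theta,\qquad \rho=K-m(3m-s)=K-m(S-3m)=\theta\Delta+3\theta^2 .$$
Write $s=3j-i$ with $i\in\{2,3,4\}$, and put $r=\rho-j$. Then (4) holds, and
$$j=\tfrac13\Delta+O(1),\qquad r=\big(\theta-\tfrac13\big)\Delta+O(1),\qquad m=\sqrt{K/3}+O(K^{1/3}).$$
Here $\frac1{15}\le\theta-\frac13\le\frac4{15}$, and $\Delta$ has order $K^{1/3}$. So the quadruple is admissible when $K$ is large. ∎

*Proof of Theorem 2.* Apply Lemma 8 to $K=k+1$. For large $k$ we have $K>2(m+1)^2$, since $K\sim 3m^2$. Proposition 7 and (1) now give
$$\sqrt{4k/3}\ \le\ d(k)\ \le\ d_{\rm irr}(k)\ \le\ 2m+2\ =\ \sqrt{4k/3}+O(k^{1/3}).\qquad∎$$

## 5. Bidegrees and cobordisms

### 5.1 The lower bound in Theorem 3(a)

For $p<16$ the bound is negative, so assume $p\ge16$. Put
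$$N=\lfloor\sqrt p\rfloor\ge4,\qquad a=\Big\lfloor\frac p{2N}\Big\rfloor,\qquad b=\Big\lfloor\frac{3q}{2N}\Big\rfloor .$$
Give $x$ and $y$ the weights $1/q$ and $1/p$. Then $y^a$ has weight at most $\frac1{2N}$, and both monomials of $y-x^b$ have weight at most $\frac3{2N}$.

By Proposition 6, the polynomial $G_{N-1}(y-x^b,y^a)$ has bidegree $(p,q)$ and has an $A_{K-1}$ point, where
$$K=ab(N-1)^2\ \ge\ \tfrac34pq\Big(1-\frac{2N}p\Big)\Big(1-\frac{2N}{3q}\Big)\Big(1-\frac1N\Big)^2\ \ge\ \tfrac34pq\Big(1-\frac{8N}{3p}-\frac2N\Big).$$
Since $\frac45\sqrt p\le N\le\sqrt p$, we get
$$K\ \ge\ \tfrac34pq-\tfrac{31}8q\sqrt p\ \ge\ \tfrac34pq-4q\sqrt p+1 .$$

### 5.2 Proof of Theorem 3(b)

We adapt the standard passage from singular curves to cobordisms [F, §2] so that it produces every $\ell$.

Put $K=k(p,q)+1$. The polynomial $y^2-x^3$ shows that $K\ge3$. Let $F$ have bidegree $(p,q)$ and an $A_{K-1}$ point. Translations and diagonal scalings preserve the bidegree, so we may put this point at the origin.

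The quadratic part of $F$ is a nonzero square. The argument below does not use $p\le q$, so after exchanging the variables if necessary we may assume $F_{yy}(0)\neq0$. By the Morse lemma with parameters, and after rescaling $x$, there are local coordinates $(x,w)$ in which
$$F=w^2-\varphi(x),\qquad \varphi(x)=x^K+O(x^{K+1}).$$
Fix $\eta>0$ such that the bidisc $|x|,|y|\le\eta$ lies in this chart.

**The inner sphere.** Let $1\le\ell\le K$. Choose a round disc $\{|\xi-\xi_0|\le r_0\}$ that has exactly $\ell$ of the $K$-th roots of unity in its interior and none on its boundary. For small $\tau>0$, introduce affine coordinates $X,Y$ by
$$x=\tau(\xi_0+r_0X),\qquad y=\eta Y,$$
and let $F_1(X,Y)=F(x,y)+\tau^K$. In the region $|X|\le2$, $|Y|\le1$, the curve $F_1=0$ is given by
$$w^2=\tau^K\big((\xi_0+r_0X)^K-1+O(\tau)\big).$$
Over $|X|\le1$ this is a double cover with $\ell$ simple branch points. Over $|X|=1$ it is therefore the closed two-strand braid with $\ell$ positive crossings.

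Near $|X|=1$ the two sheets are locally graphs $Y=Y_\pm(X)$, and these tend to $0$ in $C^1$ as $\tau\to0$. For small $\tau$ they are thus transverse to all the hypersurfaces $|X|^2+t|Y|^2=1$ with $0\le t\le1$. Letting $t$ run from $0$ to $1$ shows that $F_1=0$ meets the unit sphere transversally in $T(2,\ell)$.

**The outer sphere.** Put
$$F_2=F_1+\varepsilon(Y^p-X^q)+\varepsilon'$$
with $\varepsilon,\varepsilon'$ small and generic. The curve $Z=\{F_2=0\}$ is smooth and still meets the unit sphere transversally in $T(2,\ell)$.

Let $F_\infty$ be the part of $F_2$ of weight exactly $1$. It is squarefree and contains both $X^q$ and $Y^p$, so its link is $T(p,q)$. For $0\le t\le1$, the curve $F_\infty+t(F_2-F_\infty)=0$ has $p$ sheets over large $|X|$. They satisfy
$$Y=\zeta X^{q/p}\big(1+o(1)\big),\qquad \frac XY\frac{dY}{dX}=\frac qp+o(1),$$
uniformly in $t$, where the $p$ constants $\zeta$ are distinct and nonzero. All these curves are therefore transverse to a sufficiently large sphere. So $Z$ meets that sphere in $T(p,q)$, and the part of $Z$ between the two spheres is the required algebraic cobordism.

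**Optimality.** By the local Thom conjecture [KM, Corollary 1.3], the part of $Z$ in either ball has maximal Euler characteristic among smooth oriented surfaces with the same boundary and no closed components. These maxima are attained by the Milnor fibres, so they equal $2-\ell$ and $1-(p-1)(q-1)$. The cobordism thus has Euler characteristic $(\ell-1)-(p-1)(q-1)$.

The part of $Z$ in the large ball is connected, because any two components of $T(p,q)$ have positive linking number. If $\ell$ is odd, the inner sphere cuts this surface along a single circle, so the cobordism is connected too. ∎

### 5.3 The upper bounds in Theorem 3

We use two classical facts about the link signature $\sigma$.

First, a connected cobordism $M$ between links $L$ and $L'$ satisfies $|\sigma(L)-\sigma(L')|\le-\chi(M)$ [M].

Second, consider the $\mu=(p-1)(q-1)$ numbers $i/p+j/q$ with $0<i<p$ and $0<j<q$, counted with multiplicity. Then $-\sigma(T(p,q))$ is the number of them in $(\frac12,\frac32)$ minus the number of them outside $[\frac12,\frac32]$ [B, St]. In particular $-\sigma(T(2,\ell))=\ell-1$.

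Let $\lambda$ be the number of pairs of positive integers with $i/p+j/q<\frac12$. The symmetry $(i,j)\mapsto(p-i,q-j)$ gives
$$-\sigma(T(p,q))\le\mu-4\lambda .$$
The unit squares $(i-1,i]\times(j-1,j]$ belonging to these $\lambda$ pairs cover the triangle
$$\Big\{(\alpha,\beta):\ \alpha,\beta>0,\ \ \frac\alpha p+\frac\beta q<\frac12-\frac1p-\frac1q\Big\}.$$
Comparing areas gives $\lambda\ge\frac18pq-\frac12(p+q)$. If the triangle is empty, this inequality holds trivially.

Now suppose there is an optimal cobordism from $T(2,\ell)$ to $T(p,q)$. Then
$$(\ell-1)-(\mu-4\lambda)\le\mu-(\ell-1),$$
and so
$$\ell-1\le\mu-2\lambda\le\tfrac34pq+1 .$$
This proves (c).

One of the numbers $k(p,q)$ and $k(p,q)+1$ is odd. Applying (b) and (c) to it gives $k(p,q)\le\frac34pq+2$. This completes the proof of Theorem 3. ∎

### 5.4 Proof of Corollary 4

A polynomial of degree at most $d$ has bidegree $(d,d)$ and also bidegree $(d,d+1)$. So the first statement follows from Theorems 1 and 3(b).

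For the second statement, let $k$ be large, and put $n=\lceil\sqrt{(k+2)/3}\,\rceil$ and $d=2n+2$. Let $\ell$ be the odd number in $\{k+1,k+2\}$. Since $\ell\le3n^2$, Theorems 1 and 3(b) give an optimal cobordism from $T(2,\ell)$ to $T(d,d)$. If $\ell=k+2$, compose it with the one-saddle cobordism from $T(2,k+1)$ to $T(2,k+2)$. The result is again optimal. Hence
$$d_{\rm sm}(k)\le 2n+2=\sqrt{4k/3}+O(1).$$
Conversely, Theorem 3(c) gives $k\le\frac34d_{\rm sm}(k)^2+1$. ∎

**Remark.** The linear term of $k(d)$ remains open. In degree $2N$, the lower bound of Theorem 1 and the upper bound (1) differ by $3N-1$.

## References

[AGV] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of Differentiable Maps, Vol. I*, Birkhäuser, 1985.

[BF] S. Baader, P. Feller, *Asymptotics of the smooth $A_n$-realization problem*, arXiv:2303.15434.

[B] E. Brieskorn, *Beispiele zur Differentialtopologie von Singularitäten*, Invent. Math. 2 (1966), 1–14.

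[F] P. Feller, *Optimal cobordisms between torus knots*, Comm. Anal. Geom. 24 (2016), 993–1025; arXiv:1501.00483.

[GN] S. M. Gusein-Zade, N. N. Nekhoroshev, *Singularities of type $A_k$ on plane curves of a chosen degree*, Funct. Anal. Appl. 34 (2000), 214–215; arXiv:math/9906147.

[H] A. Hirano, *Construction of plane curves with cusps*, Saitama Math. J. 10 (1992), 21–24.

[K] J. Kollár, *Planar, rational curves over $\mathbb F_2$ whose only singularity is a double point*, arXiv:2603.04211.

[KM] P. B. Kronheimer, T. S. Mrowka, *Gauge theory for embedded surfaces, I*, Topology 32 (1993), 773–826.

[M] K. Murasugi, *On a certain numerical invariant of link types*, Trans. Amer. Math. Soc. 117 (1965), 387–422.

[O] S. Yu. Orevkov, *Some examples of real algebraic and real pseudoholomorphic curves*, in: Perspectives in Analysis, Geometry, and Topology, Progr. Math. 296, Birkhäuser, 2012, 355–387.

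[P] U. Persson, *Horikawa surfaces with maximal Picard numbers*, Math. Ann. 259 (1982), 287–312.

[Sch] J. Schneider, *Plane curves of fixed bidegree and their $A_k$-singularities*, North-West. Eur. J. Math. 6 (2020); arXiv:1808.05133.

[St] J. Steenbrink, *Intersection form for quasi-homogeneous singularities*, Compositio Math. 34 (1977), 211–223.
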